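# Tight Memory–Regret Tradeoffs for the Experts Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study prediction with $n$ experts over $T$ rounds using $S$ bits of memory. Peng and Rubinstein determined the optimal regret against an oblivious adversary up to polylogarithmic factors, and left a polynomial gap against an adaptive adversary. We close that gap. Over a wide range of parameters we also determine both tradeoffs up to constant factors: the optimal regret is $\Theta(\sqrt{nT\log(nT)/S})$ against an oblivious adversary and $\Theta(T\sqrt{n\log n}/S)$ against an adaptive one. Both upper bounds and both lower bounds are new.

## 1. Introduction

### Model

An $S$-bit algorithm has states $M_t\in\{0,1\}^S$. In round $t$ it draws fresh randomness $\omega_t$ and plays an expert $i_t=f_t(M_{t-1},\omega_t)\in[n]$. It then sees a loss vector $\ell_t\in[0,1]^n$ and sets $M_t=g_t(M_{t-1},\omega_t,\ell_t)$. As in the formal model of [PR23], memory means the state kept between rounds. The regret is

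$$\mathbb E\Big[\sum_{t=1}^T\ell_t(i_t)-\min_i\sum_{t=1}^T\ell_t(i)\Big].$$

An *oblivious* adversary fixes all losses in advance. An *adaptive* adversary chooses $\ell_t$ knowing $i_1,\dots,i_{t-1}$. Let $R_{\rm obl}$ and $R_{\rm ad}$ be the respective minimax regrets of $S$-bit algorithms. Throughout, $n,T\ge2$ and $S\geq 1$, and a word has $O(\log(nT))$ bits.

### Previous results

*Oblivious adversary.* Srinivas, Woodruff, Xu and Zhou [SWXZ22] proved the lower bound $\Omega(\min\{T,\sqrt{nT/S}\})$. Improving on [PZ23] and the concurrent [ACNS23], Peng and Rubinstein [PR23] proved $R_{\rm obl}=\tilde O(\sqrt{nT/S})$. Their analysis uses $O(\log^{22}(nT))$ words to obtain regret $\sqrt{nT}\,\mathrm{polylog}(nT)$. Later work extends this guarantee to interval regret with two queries [BGWWZ26] and to bandit feedback [XWHGS26], again up to polylogarithmic factors.

*Adaptive adversary.* [PR23] proved $R_{\rm ad}=\tilde O(\sqrt{nT/S}+T\sqrt n/S)$. They also proved $R_{\rm ad}=\tilde\Omega(Tn/S^2)$ for $\sqrt n\le S\le n/\mathrm{polylog}\,n$. Thus, over long horizons, the memory needed for regret $\varepsilon T$ was known to lie between roughly $\sqrt{n/\varepsilon}$ and $\sqrt n/\varepsilon$. Woodruff, Zhang and Zhou [WZZ23] treat the case in which the best expert makes few mistakes. To my knowledge, the general bounds above have not been improved.

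### New results

Let $\phi(z)=\sqrt{\ln(2+z)/(2+z)}$. Below, $c>0$ and $C$ are absolute constants.

**Theorem 1 (lower bounds).**

(a) If $S\le n$, then $R_{\rm obl}\ge cT\,\phi(ST/n)$.

(b) If $S\le cn$ and $T\ge S$, then $R_{\rm ad}\ge cT\,\phi(S^2/n)$.

**Theorem 2 (oblivious algorithm).** For every $k\ge1$, regret $O(\sqrt{nT/k}+\sqrt{T\log n})$ is achievable against an oblivious adversary with $O(k+\log^2T)$ words.

**Theorem 3 (adaptive algorithm).** If $S\le\min\{T,n/\log n\}$, then

$$R_{\rm ad}=O\left(\frac{T\sqrt{n\log n}}{S}+\log n\,\sqrt{\frac{nT}S}\right).$$

**Corollary 4 (tight tradeoffs).** Fix $\alpha>0$ and let $n$ be sufficiently large.

(i) If $C\log^3(nT)\le S\le n$ and $ST\ge n^{1+\alpha}$, then
$$R_{\rm obl}=\Theta_\alpha\left(\sqrt{nT\log(nT)/S}\right).$$

(ii) If $n^{1/2+\alpha}\le S\le n/\log n$ and $T\ge S\log n$, then
$$R_{\rm ad}=\Theta_\alpha\left(T\sqrt{n\log n}/S\right).$$

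*Proof.* For (i), use Theorem 2 with $k=\Theta(S/\log(nT))$, and Theorem 1(a) together with $nT\le(ST/n)^{1+2/\alpha}$. For (ii), use Theorem 3, and Theorem 1(b) together with $S^2/n\ge n^{2\alpha}$. ∎

For example, take $S=n^{3/4}$ and $T=n^2$. The optimal average regret against an adaptive adversary was known to lie between roughly $n^{-1/2}$ and $n^{-1/4}$. It is $\Theta(n^{-1/4}\sqrt{\log n})$.

We do not claim constant-factor tightness outside the ranges of Corollary 4. Theorem 1 does show that the adaptive upper bound of [PR23], capped at $T$, is tight up to polylogarithmic factors for all $T$ and all $\mathrm{polylog}(nT)\le S\le cn$.

### Sources of ideas

- Biased-coin instances and their information-theoretic analysis go back to [Sha14, SWXZ22].
- The information measure in Lemma 5, and the idea of gaining a logarithm by using all time scales, come from Braverman, Garg and Woodruff [BGW20].
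- Sampling and evicting experts goes back to [SWXZ22, PZ23].
- From [PR23] we take four ideas: penalizing recently played experts, treating the memory at the start of an epoch as advice, preventing sampled experts from influencing their own eviction, and observing experts before committing to them.
- Lemma 7 is a variant of potential-based regret matching [CL06].

The proofs use only textbook facts. Notation is local to each section.

## 2. Lower bounds

Our adversaries do not depend on the algorithm. By averaging, we may therefore fix its randomness and assume it is deterministic.

Information is measured in nats. We use Pinsker's inequality $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$ and the following facts.

- **(I1)** If $U_1,\dots,U_n$ are independent given $W$, then $\sum_iI(U_i;V\mid W)\le I(U_1,\dots,U_n;V\mid W)\le H(V\mid W)$.
- **(I2)** If $U$ is independent of $W$, $\mathbb Ef(U)=0$ and $|f|\le\gamma$, then $\mathbb E\big[\mathbb E[f(U)\mid V,W]^2\big]\le2\gamma^2I(U;V\mid W)$. This follows from Pinsker's inequality.
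- **(Hardy)** For $u_d\ge0$, we have $\sum_b\big(\frac1b\sum_{d\le b}u_d\big)^2\le4\sum_du_d^2$.

### 2.1 A small memory is insensitive to most coordinates

**Lemma 5.** Let $0<\varepsilon\le1/4$ and $\tau=\lfloor\varepsilon^{-1/2}\rfloor$. For $\theta\in\{0,1\}^n$, let $\xi_1,\dots,\xi_L\in\{\pm1\}^n$ have mutually independent entries with $\mathbb E\xi_{t,i}=\varepsilon\theta_i$. Let $V_0$ be fixed, and let $V_t$ be a function of $(t,V_{t-1},\xi_t)$. Suppose that whenever $0\le t-u\le\tau$, each value of $V_u$ leaves at most $e^B$ possible values of $V_t$.

Let $P_\theta$ be the law of $V_L$. Then for every $\theta$,

$$K:=\sum_{i:\theta_i=0}\mathrm{KL}(P_\theta\,\|\,P_{\theta+e_i})\le\frac{36\,\varepsilon^2(L+\tau)B}{\ln(1/\varepsilon)}.$$

*Proof.* Put $V_t=V_0$ for $t<0$ and $V_t=V_L$ for $t>L$, with additional inputs $\xi_t$ that are ignored. All expectations are under $\theta$. Sums over $t$ run over $1,\dots,L+\tau$, and sums over $i$ run over the coordinates with $\theta_i=0$. Put $F=(L+\tau)B$.

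*Step 1: an information budget.* For $1\le d\le\tau$ let

$$a_d=\sum_{t,i}I(\xi_{t-d+1,i};V_t\mid V_{t-d}).$$

Let $t-\tau<s\le t$. Given the inputs before time $s$, the law of $(\xi_s,V_t)$ depends only on $V_{s-1}$. Hence

$$I(\xi_s;V_t\mid V_{s-1})=I(\xi_s;V_t\mid V_{t-\tau},\xi_{t-\tau+1},\dots,\xi_{s-1}).$$

By the chain rule, these terms sum over $s$ to at most $H(V_t\mid V_{t-\tau})\le B$. So (I1) gives $\sum_da_d\le F$.

Also, for $u<s$, the sign $\xi_{s,i}$ is independent of $(V_u,V_{s-1})$. Therefore

$$I(\xi_{s,i};V_t\mid V_u)\le I(\xi_{s,i};V_t\mid V_u,V_{s-1})=I(\xi_{s,i};V_t\mid V_{s-1}).\tag{1}$$

*Step 2: observing the state every $b$ steps.* Fix $1\le b\le\tau$ and define

$$\Lambda_{t,i}=\prod_{s=t-b+1}^t(1+\varepsilon\xi_{s,i}),\qquad\Delta_{t,i}=\mathbb E[\Lambda_{t,i}-1\mid V_{t-b},V_t].$$

Changing $\theta$ to $\theta+e_i$ multiplies the transition probability from $V_{t-b}$ to $V_t$ by $1+\Delta_{t,i}$. We have $\mathbb E\Delta_{t,i}=0$ and $\Delta_{t,i}\ge-\varepsilon b\ge-1/2$. Since $-\ln(1+x)\le-x+x^2$ for $x\ge-1/2$, the expected KL divergence of this transition is at most $\mathbb E\Delta_{t,i}^2$.

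Along any residue class of $t$ modulo $b$, the states form a Markov chain from $V_0$ to $V_L$. Apply the chain rule and data processing to each class, and sum over the $b$ classes. This gives

$$bK\le\sum_{t,i}\mathbb E\Delta_{t,i}^2.$$

Write $\Lambda_{t,i}-1=\varepsilon\sum_s\xi_{s,i}+E_{t,i}$. The remainder $E_{t,i}$ has mean zero, satisfies $|E_{t,i}|\le(\varepsilon b)^2$, and depends only on coordinate $i$ of these $b$ inputs. By (I2) and (I1),

$$\sum_{t,i}\mathbb E\big[\mathbb E[E_{t,i}\mid V_{t-b},V_t]^2\big]\le2(\varepsilon b)^4F.$$

By (I2) and (1), for each $d\le b$,

$$\sum_{t,i}\mathbb E\big[\mathbb E[\xi_{t-d+1,i}\mid V_{t-b},V_t]^2\big]\le2a_d.$$

The triangle inequality in $L^2$, followed by division by $b$, now gives

$$\sqrt{K/b}\le\frac{\varepsilon}{b}\sum_{d\le b}\sqrt{2a_d}+\varepsilon^2b\sqrt{2F}.$$

*Step 3: combining the scales.* Take Euclidean norms over $b=1,\dots,\tau$ and apply Hardy's inequality:

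$$\Big(K\sum_{b\le\tau}\frac1b\Big)^{1/2}\le2\varepsilon\sqrt{2F}+\varepsilon^2\tau^{3/2}\sqrt{2F}\le3\varepsilon\sqrt{2F}.$$

Finally, $\sum_{b\le\tau}1/b\ge\ln(\tau+1)\ge\frac12\ln(1/\varepsilon)$. ∎

**Choice of bias.** Given $S\le n$ and a length $L$, put

$$z=SL/n,\qquad\varepsilon=2^{-11}\phi(z).\tag{2}$$

Since $z\le L$, we have $\tau=O(L^{1/4})$. So $\tau\le L$ once $L$ exceeds an absolute constant. Since $\ln x\le\sqrt x$, we also have $\ln(1/\varepsilon)\ge\frac14\ln(2+z)$. For such $L$, any process of length at most $L$ with $B\le2S$ therefore satisfies

$$K\le\frac{144\,n\,\varepsilon^2z}{\ln(1/\varepsilon)}\le576\cdot2^{-22}n\le2^{-12}n.\tag{3}$$

**Proof of Theorem 1(a).** If $T$ is bounded by a constant, use one round of independent fair losses in $\{0,1\}$, followed by zero losses. This forces regret at least $1/4$.

Otherwise take (2) with $L=T$. Choose $i^*$ uniformly, and put $\theta=e_{i^*}$ and $\ell_t(i)=(1-\xi_{t,i})/2$. Apply (3) at $\theta=0$ to the memory states up to time $t-1$. By the Pinsker and Cauchy–Schwarz inequalities,

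$$\Pr[i_t=i^*]\le\frac1n+\sqrt{\frac K{2n}}\le\frac34.$$

Each round thus contributes expected regret at least $\varepsilon/8$ against $i^*$. ∎

### 2.2 Resampling weakens advice

The adaptive adversary will reuse a hidden set of good experts over many epochs, so the algorithm may enter an epoch with $S$ bits of information about that set. We handle this by resampling half of the coordinates in each epoch. No direct product theorem is needed.

**Lemma 6.** Let $Z\in\{0,1\}^n$ have i.i.d. coordinates, and let $M$ be jointly distributed with $Z$. Independently of $(Z,M)$, choose a uniformly random $A\subseteq[n]$. Let $\theta$ agree with $Z$ on $A$, and draw its other coordinates afresh from the same distribution. Then

$$\sum_iI(\theta_i;M,\theta_{-i})\le H(M).$$

*Proof.* Since $\theta_i$ is independent of $(A,\theta_{-i})$,

$$\begin{aligned}I(\theta_i;M,\theta_{-i})&\le I(\theta_i;M\mid A,\theta_{-i})\\&=2^{-n}\sum_{A\ni i}I(Z_i;M\mid Z_{A\setminus\{i\}})=2^{-n}\sum_{A\not\ni i}I(Z_i;M\mid Z_A).\end{aligned}$$

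For each fixed $A$, (I1) gives $\sum_{i\notin A}I(Z_i;M\mid Z_A)\le H(M)$. ∎

### 2.3 Proof of Theorem 1(b)

Taking $c$ small makes $n$ large and ensures $S\le2^{-18}n$. We may assume $S\ge\sqrt n$: otherwise increase $S$ to $\lceil\sqrt n\rceil$, which changes $\phi(S^2/n)$ by a constant factor. Put $N=2^{12}S$ and $p=N/n\le1/64$.

If $S\le T<N$, the claim follows from part (a). So assume $T\ge N$, and choose $\varepsilon$ by (2) with $L=N$.

**The adversary.** Draw $Z$ once, with i.i.d. Bernoulli$(p)$ coordinates. Divide time into epochs of $N$ rounds, the last possibly shorter. In each epoch, draw a new $\theta$ from $Z$ as in Lemma 6, and draw independent signs with $\mathbb E\xi_{t,i}=\varepsilon\theta_i$. Set

$$\ell_t(i)=\begin{cases}1/2&\text{if $i$ was played earlier in this epoch},\\(1-\xi_{t,i})/2&\text{otherwise.}\end{cases}$$

Call expert $i$ a *hit* of an epoch if $\theta_i=1$ and $i$ is played in that epoch.

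**Claim.** Each epoch has at most $N/16$ hits in expectation.

*Proof.* Let $M$ be the memory at the start of the epoch. Given $(M,\theta)$, the run of the epoch is independent of $Z$. Let $q_i(M,\theta)$ be the conditional probability that $i$ is played.

Fix $M$, and let $V_t$ consist of the current memory and the set of experts played so far in the epoch. This is a process as in Lemma 5. Given $V_u$, the state at a given time at most $\tau$ rounds later has at most $2^Sn^\tau$ possible values. This is at most $e^{2S}$, because $\tau\ln n=O(n^{1/4}\ln n)\le S$.

So (3) applies. By the Pinsker and Cauchy–Schwarz inequalities,

$$\frac1n\sum_i\mathbb E\big[q_i(M,\theta+e_i)-q_i(M,\theta)\mid\theta_i=0\big]\le\sqrt{\frac{2^{-12}}{2(1-p)}}\le\frac1{64}.\tag{4}$$

At most $N$ experts are played in the epoch, so

$$\frac1n\sum_i\mathbb E[q_i(M,\theta)\mid\theta_i=0]\le\frac N{(1-p)n}\le\frac1{32}.\tag{5}$$

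Let $\nu_i^b$ be the law of $(M,\theta_{-i})$ given $\theta_i=b$, and let $\delta_i=\mathrm{TV}(\nu_i^0,\nu_i^1)$. Then

$$I(\theta_i;M,\theta_{-i})\ge p\,\mathrm{KL}\big(\nu_i^1\,\|\,p\nu_i^1+(1-p)\nu_i^0\big)\ge2p(1-p)^2\delta_i^2\ge p\delta_i^2.$$

Lemma 6 therefore gives

$$\frac1n\sum_i\delta_i\le\sqrt{\frac S{pn}}=\frac1{64}.\tag{6}$$

By the definition of $\delta_i$,

$$\Pr[i\text{ is played}\mid\theta_i=1]\le\delta_i+\mathbb E[q_i(M,\theta+e_i)\mid\theta_i=0].$$

By (4)–(6), the average of the right side over $i$ is at most $1/16$. Multiplying by $pn=N$ proves the claim. ∎

**The regret.** Call $1-2\ell_t(i)$ the *gain* of $i$ in round $t$, and let $G_i$ be its total gain. The algorithm's expected total gain is $\varepsilon$ times the expected total number of hits. This is at most $\varepsilon\lceil T/N\rceil N/16\le\varepsilon T/8$.

In any epoch, the expected number of $i$ with $Z_i=\theta_i=1$ is at least $N/2$. In expectation, at most $N/16$ of them are played. Hence

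$$\mathbb E\sum_iZ_iG_i\ge\tfrac7{16}\varepsilon TN.$$

Put $g(Z)=\max_i\mathbb E[G_i\mid Z]\in[0,\varepsilon T]$ and $|Z|=\sum_iZ_i$. Then

$$\tfrac7{16}\varepsilon TN\le\mathbb E[|Z|\,g(Z)]\le N\,\mathbb Eg(Z)+\varepsilon T\,\mathbb E(|Z|-N)_+\le N\,\mathbb Eg(Z)+\varepsilon T\sqrt N.$$

As $N\ge2^{12}$, we get $\mathbb E\max_iG_i\ge\mathbb Eg(Z)\ge3\varepsilon T/8$. Regret is half the difference in gains, so it is at least $\varepsilon T/8=\Omega(T\phi(S^2/n))$. ∎

## 3. The oblivious algorithm

The algorithm is a stack of layers. Each layer compares sampled experts only with the layer below, so a sampled expert cannot affect its own eviction. Each small layer reduces the regret *averaged over all experts* by a constant factor. Once this average is small, a final layer can afford to sample fast enough to catch the best expert.

Round all losses down to multiples of $1/T$. This changes the regret by at most $1$. For a sequence $r$, write $r[s,t]=\sum_{u=s}^tr_u$, with empty sums equal to zero.

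### 3.1 Combining predictions

Let $\delta\in(0,1]$ and $\eta=\delta/8$. Consider tracks $v=0,\dots,m$ with losses $c_t^v\in[0,1]$. Give them priors $\pi_0=1/2$ and $\pi_v=1/(2m)$ for $v\ge1$.

The *combiner* keeps numbers $y_v$, initially zero. In round $t$ it uses the distribution $p_t(v)\propto\pi_v\sinh(\eta y_v(t-1))$, or track $0$ if all these weights vanish. Given any $b'_t$ with $0\le b'_t\le\sum_vp_t(v)c_t^v$, it sets

$$y_v(t)=\big(y_v(t-1)+b'_t-c_t^v-\delta\big)_+.$$

In particular, $(b'-c^v-\delta)[s,t]\le y_v(t)$ for every $s$.

**Lemma 7.** At all times, $y_0\le17/\delta$ and $\sum_{v\ge1}e^{\delta y_v/8}\le8m$.

*Proof.* Both bounds follow from $\Phi:=\sum_v\pi_v\cosh(\eta y_v)\le2$, which we prove by induction. Initially $\Phi=1$.

For $|u|\le1$, we have $\cosh((z+u)_+)\le\cosh(z+u)\le(1+u^2)\cosh z+u\sinh z$. Apply this with $z=\eta y_v(t-1)$ and $u=\eta(b'_t-c_t^v-\delta)$, so that $|u|\le2\eta$. The choice of $p_t$ gives $\sum_v\pi_v\sinh(\eta y_v(t-1))(b'_t-c_t^v)\le0$. Using $\sinh z\ge\cosh z-1$, we obtain

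$$\Phi_t\le(1+4\eta^2)\Phi_{t-1}-8\eta^2(\Phi_{t-1}-1)=(1-4\eta^2)\Phi_{t-1}+8\eta^2\le2.\qquad∎$$

### 3.2 One layer

A *predictor* proposes a distribution over experts in each round. After seeing $\ell_t$, it reports a *nominal loss* $b_t\in[0,1]$. It also has a fixed *allowance* $D\ge0$. Both $b_t$ and $D$ are multiples of $1/T$. Define

$$r_t^i=b_t-D-\ell_t(i),\qquad x_i(t)=\max_{1\le s\le t+1}r^i[s,t]\in[0,T].$$

A run of the predictor is *$X$-good* if $\sum_ix_i(t)\le nX$ for every $t$.

A *layer* has parameters $m\le n$, $X\ge1$ and $\delta\in(0,1]$, with $\delta$ a multiple of $1/T$. Put $\rho=m/(4nX)$. The layer has $m$ slots. It turns an input predictor into an output predictor by doing the following in each round.

1. Each expert independently creates a *particle* with probability $\rho$. Its initial balance is $-U$, with $U$ uniform on $\{0,1/T,\dots,(T-1)/T\}$. The particle takes a free slot and keeps it until deleted. If no slot is free, the whole algorithm *aborts* and plays expert 1 from then on.
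2. Track $v\ge1$ follows the expert in slot $v$. Track $0$ and all empty slots follow the input predictor and are assigned loss $b_t$. The output distribution is the combiner's mixture of the tracks.
3. After seeing $\ell_t$, the output nominal loss $b'_t$ is $\sum_vp_t(v)c_t^v$ rounded down to a multiple of $1/T$. Update the combiner.
4. Add $r_t^i$ to the balance of every particle of expert $i$. Delete all particles with balance at most zero.

The output allowance is $D+\delta$. A layer stores $O(m)$ words.

The adversary is oblivious and a layer never influences its input, so we may condition on the entire input run. We analyze the particles as if slots were unlimited, which agrees with the real layer until an abort. Particles belonging to different pairs (expert, birth round) are then independent.

Fix $i$ and $t$, and let $W_i(s)=\max_{s\le s'\le t+1}r^i[s',t]$. Thus $W_i(1)=x_i(t)$ and $W_i(t+1)=0$. Since $r_s^i\le1$, the probability that a particle of $i$ is born in round $s$ and is alive after round $t$ is exactly

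$$\rho\Big(\min_{s\le u\le t}r^i[s,u]\Big)_+=\rho\big(W_i(s)-W_i(s+1)\big).\tag{7}$$

By independence,

$$\Pr[\text{no particle of $i$ born before $s$ is alive after $t$}]\le e^{-\rho(W_i(1)-W_i(s))}.\tag{8}$$

Suppose the input is $X$-good. By (7), the expected number of particles present during a round is at most $\rho(nX+n)\le m/2$. A Chernoff bound gives

$$\Pr[\text{the layer aborts}]\le Te^{-m/6}.\tag{9}$$

**Lemma 8 (contraction).** Suppose the input is $X$-good and $\delta\ge2^{12}/X$. With probability at least $1-2T^2e^{-m/1024}$, the layer does not abort and its output is $\frac{15}{16}X$-good.

*Proof.* Fix $t$. Write $x_i=x_i(t)$, and let $x'_i$ be the same quantity for the output. Statements about the output below assume there is no abort.

Put $g=b'-b-\delta$, so that $x'_i=\max_s(r^i+g)[s,t]$. By Lemma 7, the sum of $g$ over any interval is at most $17/\delta\le X/32$. Hence

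$$x'_i\le x_i+X/32\quad\text{for all }i.\tag{10}$$

Call $i$ *small* if $x_i<X/8$. For $a=0,1,\dots$, let $w_a=2^aX/16$, and let class $a$ consist of the experts with $2w_a\le x_i<4w_a$. Since $X\ge2^{12}$, at most $\log_2T$ classes are nonempty.

For $i$ in class $a$, let $s_i$ be the largest $s$ with $r^i[s,t]\ge w_a$. Call $i$ *caught* if one of its particles born no later than $s_i$ is alive after round $t$. We have $W_i(s_i+1)<w_a$. So by (8), $i$ is caught with probability at least $1-e^{-\rho w_a}$, independently of the other experts.

Put $B_a=\lfloor8m\exp(-16\cdot2^a)\rfloor$. By Lemma 7, at most $B_a$ slots have $y_v(t)>w_a/2$. Note that $\sum_a2^aB_a\le m/1024$.

Order class $a$ by nonincreasing $s_i$, breaking ties by index. Call the experts preceding its $(B_a+1)$-st caught member *exceptional*. If there is no such member, the whole class is exceptional.

*Nonexceptional experts contract.* Let $i$ be a nonexceptional member of class $a$. At least $B_a+1$ caught experts $j$ of this class have $s_j\ge s_i$, and their particles occupy distinct slots. So one such $j$ occupies, throughout rounds $s_j,\dots,t$, a slot $v$ with $y_v(t)\le w_a/2$. Since $D\ge0$,

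$$g[s_j,t]\le y_v(t)-r^j[s_j,t]\le-w_a/2.$$

For $s\le s_j$, this gives $(r^i+g)[s,t]\le x_i-w_a/2+X/32$. For $s>s_j\ge s_i$, we have $(r^i+g)[s,t]<w_a+X/32$. Using $2w_a\le x_i<4w_a$ in both cases,

$$x'_i\le\tfrac78x_i+X/32.\tag{11}$$

*Exceptional experts contribute little.* Let $U_a$ be the number of uncaught exceptional experts in class $a$. A run of consecutive uncaught experts has length at least $u$ with probability at most $e^{-\rho w_au}$, conditionally on the earlier members of the order. Hence $\Gamma=\sum_a\rho w_aU_a$ is stochastically dominated by a sum of independent mean-one exponentials, with $B_a+1$ terms for each nonempty class. There are at most $m/1024+\log_2T$ terms in total. Markov's inequality for $e^{\Gamma/2}$ gives

$$\Pr[\Gamma>m/256]\le2^{m/1024+\log_2T}e^{-m/512}\le Te^{-m/1024}.$$

If $\Gamma\le m/256$, the sum of $x_i$ over exceptional experts is at most

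$$\sum_a4w_a(B_a+U_a)\le\frac{mX}{4096}+\frac{4\Gamma}\rho\le\frac{nX}8.$$

Small experts also contribute at most $nX/8$. Use (10) for small and exceptional experts, and (11) for the rest:

$$\sum_ix'_i\le\frac78nX+\frac18\cdot\frac{nX}4+\frac{nX}{32}=\frac{15}{16}nX.$$

A union bound over $t$, together with (9), completes the proof. ∎

### 3.3 Proof of Theorem 2

Let $m=\lceil2^{12}\ln T\rceil$, and increase $k$ if necessary so that $k\ge m$. If $k>n$, run multiplicative weights on all experts. Otherwise put $X_*=\sqrt{kT/n}$. We may assume $X_*\ge2^{12}$ and $T\ge\ln(8k)$, since otherwise the claimed bound is $\Omega(T)$.

Start from the predictor that always plays expert 1, with $b_t=\ell_t(1)$ and $D=0$. It is $T$-good. Let $X_j=(15/16)^jT$, and let $J=O(\log T)$ be the first index with $X_J\le X_*$. For $j=0,\dots,J-1$, add a layer with parameters

$$m,\qquad X_j,\qquad\delta_j=\lceil2^{12}T/X_j\rceil/T\le2^{13}/X_j.$$

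By Lemma 8, with probability $1-O(1/T)$ none of these layers aborts and the resulting predictor is $X_*$-good. Let $b$ be its nominal loss. Its allowance is the geometric sum $D=\sum_j\delta_j=O(1/X_*)$.

Add a final layer with $k$ slots and parameters $X_*$ and $\delta=\lceil\sqrt{T\ln(8k)}\rceil/T$. Play from its output distribution. The total memory is $O(k+\log^2T)$ words. By (9), all failure events together contribute $O(1)$ to the expected regret.

Condition on an $X_*$-good input to the final layer. Let $i$ be the best expert, and define $W_i$ with $t=T$. Let $s$ be the birth round of the oldest particle of $i$ in the final layer that is alive after round $T$. Put $s=T+1$ if there is none.

Survival implies $r^i[s,T]=W_i(s)$, and this also holds for $s=T+1$. Hence

$$r^i[1,s-1]\le\zeta:=W_i(1)-W_i(s).$$

Since $W_i$ is nonincreasing, $\zeta\ge0$, and (8) gives $\Pr[\zeta>y]\le e^{-\rho y}$. So $\mathbb E\zeta\le1/\rho=4\sqrt{nT/k}$.

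Apply Lemma 7 to track $0$ on $[1,s-1]$ and to the particle's slot on $[s,T]$. If there is no abort, the final nominal loss $b'$ satisfies

$$\sum_t\big(b'_t-\ell_t(i)\big)\le(D+\delta)T+\frac{17+8\ln(8k)}\delta+\zeta.$$

The right side has expectation $O(\sqrt{nT/k}+\sqrt{T\log n})$. Finally, each layer rounds down by at most $1/T$ per round. So the total expected loss of the played experts exceeds the total nominal loss by at most $J+1=O(\log T)$. ∎

## 4. The adaptive algorithm

This algorithm rests on two ideas. First, whenever a privately observed expert influences the computation, we put it on a list and compete with it until the list fills. Second, when the list is cleared, we keep $O(1)$ bits per entry, and use them to double that expert's future sampling rate.

### 4.1 Description

Put

$$\varepsilon^2=\frac{n\log n}{S^2}+\frac{n\log^2n}{ST}.$$

We must obtain regret $O(\varepsilon T)$. We may assume that $n$ is large and $\varepsilon\le1/2$, so $S\ge\sqrt n$. By duplicating experts, which affects only constants, assume $n$ is a power of two. Round losses down to multiples of $1/n$, at a cost of at most $T/n\le\varepsilon T$.

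Choose an integer $k=\Theta(S/\log n)$ and a power of two $P=\Theta(S)$, with sufficiently small constants and $2\le k\le P\le S$. Set

$$h=\lceil\varepsilon k\rceil,\qquad d=\lceil\log_2(1/\varepsilon)\rceil,\qquad\lambda=\varepsilon k/P.$$

The algorithm stores:

- a partition of $[n]$ into dyadic intervals called *cells*, initially $P$ equal ones;
- a set of *active* experts with balances, initially empty;
- a *list* of experts with repetitions allowed, initially empty;
- the cumulative losses of $k$ *tracks*, for multiplicative weights.

Round $t$ proceeds as follows.

1. Each expert $i$ tosses an independent coin with heads probability $\rho_i=\lambda/|\mathrm{cell}(i)|$. An inactive expert that gets heads becomes active with balance $0$. Let $A_t$ be the active set and $N_t=|A_t|$.
2. Draw a *leader* $a_t$ uniformly from $A_t$. If $A_t$ is empty, put $a_t=1$.
3. With probability $\min\{1,N_t/k\}^d$, raise an *alarm* and draw $d$ independent uniform *witnesses* from $A_t$. Let $\chi_t\in\{0,1\}$ indicate an alarm.
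4. Track $j$ follows the $j$-th list entry if there is one, and follows $a_t$ otherwise. Play a track drawn by multiplicative weights with rate $\sqrt{\ln k/k}$.
5. After seeing $\ell_t$, define $r_t^i=\ell_t(a_t)-\chi_t-\ell_t(i)\in[-2,1]$ for every $i$. Add $r_t^i$ to the balance of each active $i$. Deactivate experts with balance at most $0$. Experts with balance at least $h$ are *promoted* and deactivated.
6. Append the leader, the witnesses and the promoted experts to the list.
7. If the list has at least $k$ entries, the current *block* ends. Halve every nonsingleton cell that contains a listed expert. Clear the list, deactivate all experts and restart multiplicative weights. If there are now more than $2P$ cells, the current *phase* also ends, and the partition is reset to its initial value.

**Memory.** Fewer than $k$ experts are active between rounds. This is clear after a round with $N_t<k$. If $N_t\ge k$, an alarm is certain, so all $r_t^i\le0$ and every newly activated expert is deactivated.

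Thus the active set, list and tracks take $O(k\log n)$ bits. The partition is a forest of full binary trees with at most $2P$ leaves. It can be stored in preorder with one bit per node, so in $O(P)$ bits. The total is at most $S$ bits.

### 4.2 Counting alarms, blocks and phases

Let $\mathsf B$ and $\mathsf F$ be the numbers of blocks and phases.

**Lemma 9.** We have $\mathbb E\sum_t\chi_t\le9\varepsilon T$, $\mathbb E\mathsf B=O(T/k)$ and $\mathbb E\mathsf F=O(T/P)$.

*Proof.* The expected number of activations in a round is at most $\sum_i\rho_i\le2P\lambda=2\varepsilon k$. Each period of activity starts at balance $0$ and ends at balance at least $-2$. It ends at balance at least $h$ if the expert is promoted. Hence

$$\sum_t\sum_{i\in A_t}r_t^i\ge h\cdot\#\text{promotions}-2\cdot\#\text{activations}.$$

Given the past, $\ell_t$ and a nonempty $A_t$, the leader is uniform on $A_t$. So the left side has expectation $-\mathbb E\sum_tN_t\chi_t$. Therefore

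$$h\,\mathbb E[\#\text{promotions}]+\mathbb E\sum_tN_t\chi_t\le4\varepsilon kT.$$

In expectation, there are thus at most $4T$ promotions, and at most $8\varepsilon T$ alarms in rounds with $N_t>k/2$. In every other round, an alarm has probability at most $2^{-d}\le\varepsilon$. This proves the first bound.

Since $\varepsilon d\le1$, the expected total number of list entries is at most $T+9\varepsilon dT+4T\le14T$. A completed block uses at least $k$ entries. A completed phase has more than $P$ splits, and so uses more than $P$ entries. The remaining bounds follow because $T\ge P\ge k$. ∎

### 4.3 Regret accumulated before an expert is listed

Fix the adversary's randomness, and fix an expert $i$. In each block, call a round *exposed* if $i$ is not on the list at the start of that round.

Partition the exposed rounds into *stages*. A stage starts at the beginning of a phase, or at the beginning of the block following one in which $i$ was listed. It ends with the round in which $i$ is next listed, or when the phase or the game ends.

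Number the stages of each phase $j=0,1,\dots$. During stage $j$, the cell of $i$ has size at most $\max\{1,2^{-j}n/P\}$. Hence $\rho_i\ge1/\sigma_j$, where the *scale* $\sigma_j$ is

$$\sigma_j=\max\{1/\lambda,\,2^{-j}\sigma_0\},\qquad\sigma_0=\frac n{\lambda P}=\frac n{\varepsilon k}.$$

For a round $t$ in a stage, split the rounds of that stage up to $t$ into intervals $I$ at the block boundaries. Define the *excess* at time $t$ to be

$$\sum_I\Big(\sum_{u\in I}r_u^i-h\Big)_+.$$

The excess increases by at most $1$ per round. Let $Y$ be its value at the end of the stage.

**Lemma 10.** Conditionally on the entire history before a stage of scale $\sigma$, we have $\Pr[Y>y+1]\le e^{-y/\sigma}$ for all $y>0$.

*Proof.* The *record* of a round consists of the coins of all experts other than $i$, the leader, the alarm indicator, the witnesses and the played expert. Let $Q$ be the law of the records in a modified process that starts from the same history but never activates $i$.

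As long as $i$ is unlisted, the records determine the losses, the other experts' balances, the list, the cells, the track weights and the excess. They do so in the same way in both processes.

Suppose $i$ is active in a round, along with $N$ other experts. Its presence changes $N_t$ from $N$ to $N+1$. This cannot increase any of the following:

- the probability $1/N_t$ of a specified active leader other than $i$;
- the probability $1-\min\{1,N_t/k\}^d$ of no alarm;
- the probability $\max\{k,N_t\}^{-d}$ of an alarm with a specified tuple of active witnesses other than $i$.

The other coins have the same law in both processes, and so does the played expert given the leader. Multiplying over rounds, for any record sequence $\mathbf r$ and any sequence $\mathbf c$ of coins of $i$ of the same length,

$$\Pr[\mathbf r,\ \mathbf c,\ i\text{ is still unlisted}]\le Q(\mathbf r)\,\mu_{\mathbf r}(\mathbf c).\tag{12}$$

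Here $\mu_{\mathbf r}$ is the product distribution whose heads probabilities are the values of $\rho_i$ determined by $\mathbf r$. Each is at least $1/\sigma$.

If $Y>y+1$, the excess first reaches $y$ before the last round of the stage, at a time when $i$ is still unlisted. Consider a record sequence $\mathbf r$ stopped at that time. We show that it determines at least $y$ rounds in which the coin of $i$ must have been tails.

Let $I=[s_0,t_0]$ be one of its intervals, with $R=r^i[s_0,t_0]>h$. For each integer $w\in[h,R]$, let $s_w$ be the largest $s\in I$ with $r^i[s,t_0]\ge w$. These rounds are distinct because $r_u^i\le1$, and there are at least $R-h$ of them. By maximality, $r^i[s_w,u]>0$ for all $u\in[s_w,t_0]$. So heads in round $s_w$ would make $i$ active and keep it active until its balance reached $h$, which would happen by round $t_0$. Then $i$ would be listed.

Summing over the intervals gives at least $y$ forced tails. Summing (12) over the possible $\mathbf c$ therefore gives at most $Q(\mathbf r)e^{-y/\sigma}$. The stopped record sequences are prefix-free, so their $Q$-probabilities sum to at most $1$. ∎

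### 4.4 Proof of Theorem 3

By Lemma 10, $Y-1$ is conditionally dominated by an exponential variable of mean $\sigma\le\sigma_0$. Since $(1-x)^{-1}\le e^{2x}$ on $[0,1/2]$,

$$\mathbb E\Big[\exp\Big(\frac{Y-1-2\sigma}{2\sigma_0}\Big)\ \Big|\ \text{history before the stage}\Big]\le1.$$

Let $\Xi_i$ be the sum of $Y-1-2\sigma$ over the at most $T$ stages of expert $i$. Iterating the last inequality gives $\mathbb Ee^{\Xi_i/(2\sigma_0)}\le1$. By Jensen's inequality,

$$\mathbb E\max_i\Xi_i\le2\sigma_0\ln n.\tag{13}$$

Each expert has at most $\mathsf B$ stages, and their scales sum to at most $2\sigma_0\mathsf F+\mathsf B/\lambda$. Therefore

$$\sum_{t\text{ exposed for }i}r_t^i\le h\mathsf B+\sum_{\text{stages}}Y\le\Xi_i+(h+1+2/\lambda)\mathsf B+4\sigma_0\mathsf F.\tag{14}$$

A block has at most $k$ rounds, because every round appends a leader. So the expected loss of the multiplicative weights mixture exceeds that of every track by at most $2\sqrt{k\ln k}$ per block, for every sequence of track losses [CL06].

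For each $i$ and each block, some track follows the leader in the exposed rounds and follows $i$ in the others. If every round is exposed, track $k$ does this. Otherwise, take the track indexed by the first occurrence of $i$ in the list. In an exposed round, this track's regret against $i$ is $r_t^i+\chi_t$. In the other rounds it is zero.

Combining (13), (14) and Lemma 9, the regret is

$$O\left(\varepsilon T+\frac Tk\Big(\sqrt{k\ln k}+h+\frac1\lambda\Big)+\Big(\frac TP+\ln n\Big)\frac n{\varepsilon k}\right).$$

Substituting $k=\Theta(S/\log n)$ and $P=\Theta(S)$ gives

$$O\left(\varepsilon T+\frac{T\log n}{\sqrt S}+\frac T\varepsilon\Big(\frac{\log^2n}S+\frac{n\log n}{S^2}+\frac{n\log^2n}{ST}\Big)\right).$$

Since $S\le n/\log n$, we have $\log^2n/S\le n\log n/S^2\le\varepsilon^2$. Every term is thus $O(\varepsilon T)$. ∎
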